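\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[margin=2cm]{geometry}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\db}{\bar\partial}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\title{Regulators in families and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Beilinson's regulator is injective, with a uniform lower bound, on the integral elements of $K_m$ ($m\geq 2$) obtained by specializing finitely many non-constant classes in a family, for all fibres outside a proper closed subset. The result is unconditional for curves, surfaces, abelian varieties and complete intersections. In general it assumes a consequence of the weight-monodromy conjecture.
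\end{abstract}

\maketitle

In \cite{Bru}, F. Brunault computed the regulator of two Siegel units and deduced several of Boyd's conjectures \cite{Boyd}. Such identities are expected because of Beilinson's conjecture \cite{Bei} that the regulator is injective on integral $K$-theory tensored with $\R$. This is not known for a single elliptic curve. Many of the elements that can be written down, such as Boyd's symbols, Bloch's elements \cite{Blo} and those of \cite{LJ,BJLR}, come in algebraic families. Our aim is to prove the injectivity, in a quantitative form, for the elements coming from such a family, over a base of any dimension.

Let $B$ be a smooth geometrically connected quasi-projective variety over a number field $K$, let $f:X\to B$ be smooth and projective, and fix a relatively ample class. Let $m\geq 2$, and let
\begin{equation*}
\Gamma\subset \CH^n(X,m)\otimes\Q=K_m(X)^{(n)}
\end{equation*}
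be a finite-dimensional subspace. Put $q=2n-m-1$ and $V=R^qf_*\Q(n)$, which has weight $-m-1$. Fix an embedding of $K$ in $\C$. Every $\xi\in\Gamma_\R$ has a class $[\xi]\in H^1(B(\C),V_\R)$, which vanishes exactly when the regulator of $\xi$ is constant (Lemma \ref{lem flat}). We fix a norm on this space.

Let $L$ be a finite extension of $K$ and $b\in B(L)$. For $\tau:L\to\C$, the regulator of $\xi_b$ at $\tau$ is a real vector $\nu_\xi(\tau b)$ in the Hodge structure $V_{\tau b}$ (see \S\ref{sec nf}). Using the Hodge norm, we put
\begin{equation*}
R(\xi_b)=\frac{1}{[L:\Q]}\sum_{\tau:L\to\C}\|\nu_\xi(\tau b)\|^{2/(m+1)}.
\end{equation*}
Let $\Gamma_b$ be the space of those $\xi\in\Gamma$ such that $\xi_b$ is \emph{unramified}, meaning that its class in $H^1(L_w,V_{\ell,b})$ is zero for every prime $\ell$ and every finite place $w\nmid\ell$. Integral elements are unramified (Remark \ref{rem int}). We will use the following condition on the fibres:
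\begin{equation}\tag{W}\label{W}
H^0(L_w,V_{\ell,b}(-1))=0\qquad\textrm{for all } L,\ b\in B(L),\ \ell \textrm{ and finite } w\nmid\ell.
\end{equation}
Finally, let $V^{\mathrm{var}}$ be the complement in $V$ of the part with finite monodromy. We say that $f$ has \emph{maximal variation} if $V^{\mathrm{var}}$ is irreducible over $\Q$ on every finite \'etale cover of $B(\C)$ and has a generically finite period map. Let $h\geq 0$ be the Weil height given by a projective embedding of $B$.

\begin{thm}\label{main thm}
Assume \eqref{W}. There exist a dense open subset $U\subset B$ and $c>0$ such that for all $b\in U(\Qb)$ and all $\xi\in\Gamma_b\otimes\R$, we have
\begin{equation}\label{main 1}
R(\xi_b)\geq c\,\|[\xi]\|^{2/(m+1)}.
\end{equation}
If $f$ has maximal variation, then $U$ and $c$ may be chosen so that
\begin{equation}\label{main 2}
R(\xi_b)\geq c\,\|[\xi]\|^{2/(m+1)}\,\bigl(1+h(b)\bigr).
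\end{equation}
\end{thm}

\begin{cor}\label{cor inj}
Assume \eqref{W}, and assume that $[\xi]\neq0$ for every nonzero $\xi\in\Gamma$. Then for every $b\in U(\Qb)$, the specialization $\Gamma\to K_m(X_b)^{(n)}$ is injective, and Beilinson's regulator is injective on $\Gamma_b\otimes\R$.
\end{cor}

There is no restriction on the degree of $b$. The bound \eqref{main 2} has the right order of magnitude, by Proposition \ref{pro big}.

\begin{remark}\label{rem W}
Since $V(-1)$ has negative weight, \eqref{W} follows from the weight-monodromy conjecture. So it holds if the fibres are curves, surfaces or abelian varieties \cite{RZ,dJ}, or complete intersections in smooth projective toric varieties \cite{Scho}. This covers, for instance, $K_2$ of Calabi--Yau threefolds of this kind. It also holds for arbitrary fibres if $n\leq m$. In that case only the largest possible weight $2q$ of $H^q$ can matter. By the Lefschetz theorems and \cite{dJ} we may assume that $X_b$ has dimension $q$ and strictly semistable reduction. The $q$-th power of the monodromy, from weight $2q$ to weight $0$, is then the map from cycles to cohomology in the top degree of the dual complex \cite{RZ}, which is bijective.
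\end{remark}

\begin{remark}\label{rem int}
If $\xi_b$ comes from a regular proper model with special fibre $Y$ at $w$, then its local class comes from $H^{q+1}(Y,\Q_\ell(n))$. This group vanishes by Deligne's bounds on weights, because $q+1<2n$. After pulling back to an alteration, we see in the same way that the integral elements of \cite{Sch} are unramified.
\end{remark}

\begin{remark}
For unramified classes, $R(\xi_b)$ is, up to normalization, the height that K. Kato attaches to the mixed motive of $\xi_b$, and the exponent $2/(m+1)$ is his \cite[\S3]{Kat}. He announces in \cite[\S4]{Kat} an asymptotic formula for this height, obtained in many cases with S. Bloch, for one motive over a curve. The independence of specialized elements of $K_2$ was proved for particular families by computing limits of regulators at the boundary \cite{LJ,BJLR}. Kerr and Tayou \cite{KT} study the positive-dimensional part of the torsion locus of one normal function. The analogues of Theorem \ref{main thm} for $K_0$ and $K_1$ are the height bounds of \cite{Sil,BMZ,Hab,DGH,GZ}. For these groups Corollary \ref{cor inj} is false: the units $t$ and $1-t$ become dependent at infinitely many points.
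\end{remark}

We do not prove Boyd's conjectures. Theorem \ref{main thm} says nothing about elements which do not deform, such as the symbols of Siegel units on a modular curve, so it does not compare them with Boyd's symbols.

The key step in the proof is that a suitable norm of the regulator, raised to the power $2/(m+1)$, is plurisubharmonic (Proposition \ref{pro psh}). For this exponent it has logarithmic growth, with poles only where $\xi$ has a residue. The divisor of residues is therefore big, except in a degenerate case which we treat by induction. An unramified specialization cannot meet this divisor at a finite place, and the regulator controls the archimedean places. Two ideas are borrowed: the use of compactness in the sphere of $\Gamma_\R$ \cite{BMZ,Hab}, and the use of the Ax--Schanuel theorem to describe the degenerate case \cite{DGH,GZ,KT}. Applications are given in Section \ref{sec appl}.

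\section{Normal functions}\label{sec nf}

In Sections \ref{sec nf}--\ref{sec bd}, $B$ is a smooth connected complex quasi-projective variety, and $V$ is a polarized variation of Hodge structure with an integral structure, of weight $-d$, where $d=m+1\geq3$. We are given an admissible variation of mixed Hodge structure
\begin{equation}\label{ext}
0\to V\to E\to\Gamma\to0
\end{equation}
where $\Gamma$ is constant of type $(0,0)$. Higher Chow cycles give rise to such extensions (see \cite[\S2]{KT}), and $[\xi]$ is the image of $\xi$ under the connecting map. The theorem of the fixed part \cite{SZ} says that the global flat sections of an admissible variation form a constant subvariation.

Put $k=d-2\geq1$ and $V_j=V^{-1-j,\,1-d+j}$. We have $\overline{V_j}=V_{k-j}$, $F^0V=\bigoplus_{j<0}V_j$ and
\begin{equation*}
V_\C=F^0V\oplus\overline{F^0V}\oplus(V_0\oplus\cdots\oplus V_k),\qquad F^{-1}V\cap V_\R=0.
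\end{equation*}
Hence every $\xi\in\Gamma_\R$ has a unique lift $s=s_\xi$ in $F^0E$ whose imaginary part lies in $V_0\oplus\cdots\oplus V_k$. It is a real-analytic global section of $E_\C$. The vector
\begin{equation*}
\nu=\nu_\xi=\im s=\nu_0+\cdots+\nu_k\qquad(\nu_j\in V_j)
\end{equation*}
represents the class of the real extension in $V_\C/(F^0V+V_\R)$. This is Beilinson's regulator.

Consider a holomorphic disc in $B$ with coordinate $z$. The flat connection decomposes as $\nabla_z=\partial+\theta$ and $\nabla_{\bar z}=\db+\theta^*$. Here $(\partial,\db)$ is the Chern connection of the Hodge metric on each $V_j$, the map $\theta:V_j\to V_{j+1}$ is holomorphic, and $\theta^*$ is both its adjoint and its conjugate.

\begin{lem}\label{lem eq}
We have $\nabla_zs=2i\,\partial\nu_0$ and $\nabla_{\bar z}s=2i\,\theta^*\nu_0$. Moreover
\begin{equation}\label{eq nu}
\partial\nu_j=-\theta\nu_{j-1},\qquad \db\nu_{j-1}=-\theta^*\nu_j\qquad(1\leq j\leq k),\qquad\db\partial\nu_0=\theta\theta^*\nu_0,
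\end{equation}
\begin{equation}\label{eq ell}
\nabla_{\bar z}\nabla_z\nu=\nabla_z(\theta^*\nu_0)+\nabla_{\bar z}(\theta\nu_k).
\end{equation}
\end{lem}

\begin{proof}
Put $s'=\nabla_zs$ and $s''=\nabla_{\bar z}s$. Then $s'\in F^{-1}V$ by transversality, and $s''\in F^0V$ because $F^0E$ is holomorphic. We have $2i(\partial\nu+\theta\nu)=s'-\overline{s''}$. The left hand side lies in $V_0\oplus\cdots\oplus V_{k+1}$, while $s'\in\bigoplus_{j\leq0}V_j$ and $\overline{s''}\in\bigoplus_{j>k}V_j$. Comparing components gives $s'$, $s''$ and the first equation of \eqref{eq nu}. The second one follows by conjugation. The identity $\nabla_{\bar z}s'=\nabla_zs''$ gives \eqref{eq ell}, and its component in $V_0$ is the third equation of \eqref{eq nu}.
\end{proof}

\begin{lem}\label{lem flat}
\begin{enumerate}
\item We have $[\xi]=0$ if and only if $s$ is flat. In this case $\|\nu\|$ is constant.
\item If $V$ has finite monodromy, then $[\xi]=0$.
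\item If $[\xi]\neq0$, the zero set of $\nu$ is covered by countably many proper complex analytic subsets of coordinate polydiscs.
\end{enumerate}
\end{lem}

\begin{proof}
(1) If $[\xi]=0$, then $\xi$ lifts to the fixed part of $E$. By uniqueness $s$ lies in this constant subvariation, so $s$ is flat and $\|\nu\|$ is constant. The converse is clear.

(2) We may assume that the monodromy is trivial, so that $F^{-1}V$ is constant. The periods of $\nabla s$ represent $[\xi]$, and they lie in $F^{-1}V\cap V_\R=0$.

(3) In a polydisc, the zero set is a countable union of connected real-analytic submanifolds. Along each of them $s$ is real, so its derivative lies in $F^{-1}V\cap V_\R=0$, and $s$ is equal to a flat real vector $s_0$. The submanifold thus lies in the analytic set where $s_0\in F^0E$. If this set were the whole polydisc, $s$ would be flat there, hence on $B$.
\end{proof}

\section{A plurisubharmonic function}\label{sec psh}

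For $\xi\in\Gamma_\R$, we define
\begin{equation*}
\Phi=\sum_{j=0}^k\binom kj\|\nu_j\|^2,\qquad \varphi_\xi=(1+\Phi)^{1/d}.
\end{equation*}

\begin{pro}\label{pro psh}
The function $\varphi_\xi$ is plurisubharmonic on $B$. Its Levi form is positive on every tangent vector for which $(\partial\nu_0,\theta\nu_k)\neq(0,0)$.
\end{pro}

\begin{proof}
We restrict to a disc. Put $a_j=\langle\partial\nu_j,\nu_j\rangle$ for $0\leq j\leq k$, and $a_j=\langle\nu_{j-1},\db\nu_{j-1}\rangle$ for $1\leq j\leq k+1$. The two definitions agree by \eqref{eq nu}, and $a_{k+1}=a_0$ by conjugation. We have $\partial_z\|\nu_j\|^2=a_j+a_{j+1}$, so that $\Phi_z=\sum_{j}\binom{k+1}{j}a_j$. For $1\leq j\leq k$, the equations \eqref{eq nu} give
\begin{equation*}
\partial_{\bar z}a_j=-\langle\theta\db\nu_{j-1},\nu_j\rangle+\|\partial\nu_j\|^2=\|\db\nu_{j-1}\|^2+\|\partial\nu_j\|^2,
\end{equation*}
and similarly $\partial_{\bar z}a_0=\|\theta^*\nu_0\|^2+\|\partial\nu_0\|^2$. Since $\|\db\nu_k\|=\|\partial\nu_0\|$ and $\|\theta^*\nu_0\|=\|\theta\nu_k\|$, we get
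\begin{equation}\label{eq levi}
\Phi_{z\bar z}=2\|\theta\nu_k\|^2+\sum_{j=0}^k\Bigl(\binom{k+1}{j}\|\partial\nu_j\|^2+\binom{k+1}{j+1}\|\db\nu_j\|^2\Bigr).
\end{equation}
On the other hand $|\Phi_z|\leq\sum_j\binom kj\|\nu_j\|(\|\partial\nu_j\|+\|\db\nu_j\|)$, and
\begin{equation*}
\binom kj\Big/\binom{k+1}{j}+\binom kj\Big/\binom{k+1}{j+1}=\frac{k+2}{k+1}=\frac d{d-1}.
\end{equation*}
The Cauchy--Schwarz inequality now gives $|\Phi_z|^2\leq\frac d{d-1}\Phi\,\Phi_{z\bar z}$. Therefore
\begin{equation*}
(\varphi_\xi)_{z\bar z}=\frac1d(1+\Phi)^{\frac1d-2}\Bigl((1+\Phi)\Phi_{z\bar z}-\frac{d-1}d|\Phi_z|^2\Bigr)\geq\frac1d(1+\Phi)^{\frac1d-2}\,\Phi_{z\bar z},
\end{equation*}
and we conclude by \eqref{eq levi}.
\end{proof}

We now describe the case where $\varphi_\xi$ is nowhere strictly plurisubharmonic. For an irreducible subvariety $Y\subset B$, let $H_Y$ be the connected algebraic monodromy group of $E$ on the smooth locus of $Y$. We need two results.

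The first is Andr\'e's theorem \cite{And}: the group $H_Y$ is normal in the generic Mumford--Tate group of $E|_Y$, and its image in $\mathrm{GL}(V)$ is semisimple. In particular its unipotent radical $\mathfrak u_Y\subset\Hom(\Gamma,V)$ is a subvariation.

The second is the Ax--Schanuel theorem in the form of \cite{BCFN,BT}. Let $P$ be the algebraic $H_Y$-torsor of frames of $E$, over a finite \'etale cover of the smooth locus of $Y$. If an algebraic subset $Z\subset P$ contains an irreducible analytic germ $\Lambda$ which lies in a horizontal leaf and has Zariski dense image in $Y$, then $\dim Z\geq\dim\Lambda+\dim H_Y$.

If $p:B\dashrightarrow B'$ is dominant with irreducible general fibre, we denote by $V^p$ the largest local subsystem of $V$ which has finite monodromy on the general fibre.

\begin{pro}\label{pro deg}
Assume that the algebraic monodromy group of $V$ is connected and that $\varphi_\xi$ is nowhere strictly plurisubharmonic. Then there exists $p:B\dashrightarrow B'$ as above, with $\dim B'<\dim B$, such that $[\xi]\in H^1(B,V^p_\R)$.
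\end{pro}

\begin{proof}
Put $T_Y=\mathfrak u_{Y,\R}\cdot\xi$, a real subvariation of $V$ on the smooth locus of $Y$. View \eqref{ext} as an extension of $\Q$ by $\Hom(\Gamma,V)$. Modulo $\mathfrak u_Y$ its monodromy is reductive, so its class is zero. Thus $[\xi]|_Y$ comes from $T_Y$, and by Lemma \ref{lem flat}(1) the derivatives of $s$ along $Y$ lie in $T_{Y,\C}$.

By Lemma \ref{lem eq}, the kernel of the real differential of $s$ is the complex subspace defined by $\partial\nu_0=\theta\nu_k=0$. It is nonzero at every point, by Proposition \ref{pro psh}. On the dense open set where its dimension is minimal, the local fibres of $s$ are complex submanifolds of positive dimension. Let $x$ be a point of this set which is Hodge generic for $E$, let $\Lambda$ be the germ of the fibre at $x$, and let $Y$ be its Zariski closure. We claim that $T_Y=0$.

Put $h_j=\dim(T_{Y,\C}\cap V_j)$. At a point of $\Lambda$ which is smooth on $Y$, the tangent space of $\Lambda$ is the kernel of $(\partial\nu_0,\theta\nu_k)$ on the tangent space of $Y$. Hence
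\begin{equation*}
\dim Y-\dim\Lambda\leq h_0+h_{k+1}.
\end{equation*}
Let $Z\subset P$ be the set of frames which send $s(x)$ into $F^0E$. It is algebraic and contains the horizontal lift of $\Lambda$. Its intersection with an orbit of $\mathfrak u_{Y,\C}$ is either empty or of codimension $\dim(T_{Y,\C}/F^0)$. The Ax--Schanuel theorem gives
\begin{equation*}
\dim Y-\dim\Lambda\geq\sum_{j\geq0}h_j\geq h_0+h_k+h_{k+1},
\end{equation*}
where we used $k\geq1$. So $h_k=0$, and $h_0=0$ by conjugation. It follows that $\partial\nu_0=0$ along $Y$, and then $\theta^*\nu_0=0$ by the last equation of \eqref{eq nu}. Thus $s$ is flat on $Y$. It is then fixed by $H_Y$, which proves the claim.

Since $x$ is Hodge generic, $H_Y$ is normal in $H_B$. For $g\in H_Y$ we get $(g-1)\mathfrak u_B\subset\mathfrak u_Y$, whence $(g-1)T_B\subset T_Y=0$. Let $G$ be the image of $H_Y$ in $\mathrm{GL}(V)$. Then $V^G$ is a subvariation on $B$, we have $T_B\subset V^G_\R$, and the period map of $V^G$ is constant on $\Lambda$. A semisimple group has finitely many connected normal subgroups, so the same $G$ occurs for a non-meagre set of points $x$. For this $G$, the period map of $V^G$ is nowhere an immersion. Its fibres are those of an algebraic morphism \cite{BBT}, and we let $p$ be the Stein factorization of this morphism at the generic point. The monodromy of $V^G$ on a fibre of its period map is finite. Therefore $T_B\subset V_\R^p$.
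\end{proof}

\section{Behaviour at the boundary}\label{sec bd}

We now assume that $B=\bar B\setminus D$, where $\bar B$ is smooth and projective, $D=\sum_\alpha D_\alpha$ has simple normal crossings, and the local monodromies are unipotent, with logarithms $N_\alpha$. For $\xi\in\Gamma_\R$, let $\res_\alpha(\xi)$ be the class of $N_\alpha e$ in $V_\R/N_\alpha V_\R$, where $e\in E_\R$ is any lift of $\xi$. Choose Weil functions $\lambda_\alpha\geq0$ for the $D_\alpha$, and put
\begin{equation*}
I(\xi)=\{\alpha:\res_\alpha(\xi)\neq0\},\qquad D_\xi=\sum_{\alpha\in I(\xi)}D_\alpha,\qquad\lambda_\xi=\sum_{\alpha\in I(\xi)}\lambda_\alpha,\qquad\lambda=\sum_\alpha\lambda_\alpha.
\end{equation*}

Consider a polydisc in which $D$ is given by $z_1\cdots z_r=0$. Let $a\in\R_{\geq0}^r$ be a nonzero vector with support $J$. For a point $z$ outside $D$ and $u\geq0$, put $z(u)=(e^{-ua_1}z_1,\ldots,e^{-ua_r}z_r,z_{r+1},\ldots)$.

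\begin{lem}\label{lem ray}
As $u\to\infty$, the quantity $u^{-d/2}\|\nu(z(u))\|$ converges, locally uniformly in $z$. The limit is nonzero if $J$ meets $I(\xi)$. It is zero if $J=\{\alpha\}$ and $\alpha\notin I(\xi)$.
\end{lem}

\begin{proof}
Put $N=\frac1{2\pi}\sum a_\alpha N_\alpha$, and let $M$ be its relative weight filtration on $E$. By admissibility \cite{Kas}, the filtration $e^{-iuN}F(z(u))$ tends exponentially fast to a filtration $F_\infty$, the pair $(F_\infty,M)$ is a mixed Hodge structure, and the $N_\alpha$ with $\alpha\in J$ are morphisms of type $(-1,-1)$. On $V$ this structure is polarized by $N$ \cite{CKS}.

Choose a real splitting $E\cong\gr^ME$ compatible with $V$ and its polarization, and let $g_u$ act by $u^{w/2}$ on $\gr_w^M$. Then $g_uF(z(u))$ tends, locally uniformly in $z$, to the filtration $e^{iN}F_\infty$ of $\gr^ME$. On $\gr^MV$ this limit is a polarized Hodge structure \cite{CKS}. Now $g_u$ is the identity on $\Gamma$, and $u^{d/2}g_u$ preserves the polarization of $V$. So $u^{-d/2}\|\nu(z(u))\|$ is the norm of the regulator of $\xi$ for the filtration $g_uF(z(u))$. It tends to the norm of the regulator $\hat\nu$ for the limit filtration.

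Lift $\xi$ to a real class $e\in\gr_0^ME$ of type $(0,0)$. By the Lefschetz decomposition, we may arrange that $x=Ne\in\gr^M_{-2}V$ is primitive. If $x=0$, then $e\in e^{iN}F^0_\infty$ and $\hat\nu=0$. If $x\neq0$, then the vectors $x,Nx,\ldots,N^kx$ are independent, and they span a Hodge substructure with $F^0=0$. In this case $\hat\nu=\im(e^{iN}e)=x-\frac16N^2x+\cdots$ is nonzero. As $\gr^M$ is exact, we have shown that $\hat\nu=0$ if and only if $\xi$ lifts to $\ker N$. This settles the case $J=\{\alpha\}$.

In general, suppose that $\xi$ lifts to $\ker N$. This kernel is a mixed Hodge substructure, so there is such a lift $e'$ in the component $I^{0,0}$ of Deligne's bigrading. For $\alpha\in J$, the vector $N_\alpha e'$ lies in $I^{-1,-1}V$ and is killed by $N$. But $N^k$ is injective on $\gr^M_{-2}V$, and $k\geq1$. Hence $N_\alpha e'=0$, and $J$ does not meet $I(\xi)$.
\end{proof}

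\begin{pro}\label{pro big}
We have $\varphi_\xi\leq C(1+\lambda_\xi)$ for some constant $C$. If $\varphi_\xi$ is strictly plurisubharmonic at some point, then $D_\xi$ is big.
\end{pro}

\begin{proof}
Near a smooth point of $D$ on $D_\alpha$, Lemma \ref{lem ray} shows that $\varphi_\xi+C\log|z_\alpha|$ is bounded above for large $C$, so it extends to a plurisubharmonic function. By Siu's decomposition, outside the singular locus of $D$ we can write $\dd\dd^c\varphi_\xi=T-\sum c_\alpha[D_\alpha]$, where $T$ is a closed positive current with no mass on $D$. The constant $c_\alpha$ is the limit of $\varphi_\xi/\lambda_\alpha$ on a general transversal disc. Thus $c_\alpha\geq0$, and $c_\alpha=0$ for $\alpha\notin I(\xi)$. The local potentials $\varphi_\xi+\sum c_\alpha\log|z_\alpha|$ of $T$ are plurisubharmonic outside a subset of codimension $2$. So they extend across it and are locally bounded above, which proves the first assertion.

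For a large integer $C$, the current $\dd\dd^c\varphi_\xi+C[D_\xi]$ is closed and positive on $\bar B$, and it represents $c_1(\mathcal O(CD_\xi))$. By Boucksom's theorem \cite{Bou}, a line bundle is big if its Chern class contains a closed positive current whose absolutely continuous part has positive volume. This gives the second assertion.
\end{proof}

We also need a lower bound for $\varphi_\xi$ which holds at the corners of $D$ and is uniform in $\xi$.

\begin{pro}\label{pro lower}
Let $\xi_0\in\Gamma_\R$ and $\varepsilon>0$. There is a constant $C$ such that for all $\xi$ close enough to $\xi_0$, we have $\lambda_{\xi_0}\leq\varepsilon\lambda+C\varphi_\xi$ on $B$.
\end{pro}

\begin{proof}
We begin with a gradient estimate. For any holomorphic map from the unit disc to $B$, the function $\|\nu\|$ has Lipschitz constant at $0$ at most $C\sup_{|z|\leq1/2}\|\nu\|$, where $C$ does not depend on the map or on $\xi$. Indeed, period maps decrease distances \cite{GS}, so after moving their value at $0$ to a fixed point they form a normal family. In the corresponding flat frame, \eqref{eq ell} is a linear elliptic system for $\nu$ whose coefficients are uniformly bounded on $|z|\leq1/2$, together with their derivatives. The same bounds hold for the Hodge metric, and we apply the interior elliptic estimate.

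Now suppose that the proposition is false. There are then $\xi_j\to\xi_0$ and $x_j\in B$ such that
\begin{equation*}
\lambda_{\xi_0}(x_j)>\varepsilon\lambda(x_j)+j\,\varphi_{\xi_j}(x_j).
\end{equation*}
We may assume that $x_j$ tends to a point of $D$, and we take coordinates centred there. Let $t_j\in\R^r$ be the vector with entries $-\log|z_\alpha(x_j)|$, all of which tend to infinity, and let $y_j\to0$ be the vector of the other coordinates. We may assume that $t_j/|t_j|$ has a limit $a$. Its support meets $I(\xi_0)$, and $\varphi_{\xi_j}(x_j)=o(|t_j|)$.

Let $M_j(t)$ be the maximum of $\varphi_{\xi_j}$ on the torus $\{|z_\alpha|=e^{-t_\alpha},\ y=y_j\}$. By Proposition \ref{pro psh}, $M_j$ is convex. It tends locally uniformly to the analogous function $M$ for $\xi_0$ and $y=0$. By Lemma \ref{lem ray}, $M$ is unbounded along rays of direction $a$, so there is a point $t_*$ with $M(t_*)>M(t_*-a)$. Let $g_j$ be a subgradient of $M_j$ at $t_*$. The $g_j$ are bounded, and $g_j\cdot a\geq M_j(t_*)-M_j(t_*-a)$. Hence there is $c>0$ such that for large $j$,
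\begin{equation}\label{eq convex}
M_j(t_j)\geq M_j(t_*)+g_j\cdot(t_j-t_*)\geq c\,|t_j|.
\end{equation}
On the other hand, Proposition \ref{pro big} and linearity in $\xi$ give $\|\nu_{\xi_j}\|\leq C(1+\lambda)^{d/2}$. We apply the gradient estimate to the universal cover of the punctured disc in each variable $z_\alpha$. The circle $|z_\alpha|=e^{-t_\alpha}$ has Poincar\'e length $O(1/t_\alpha)$. So the oscillation of $\|\nu_{\xi_j}\|$ on the torus through $x_j$ is $O(|t_j|^{d/2}/\min_\alpha t_{j,\alpha})$, which is $o(|t_j|^{d/2})$. It follows that $M_j(t_j)=o(|t_j|)$, contradicting \eqref{eq convex}.
\end{proof}

\section{The height inequality}\label{sec height}

We return to the setting of Theorem \ref{main thm}. The $\ell$-adic cycle classes define extensions $E_\ell$ of $\Gamma\otimes\Q_\ell$ by $V_\ell$ on $B$. For every complex embedding, they agree geometrically with \eqref{ext}.

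For the induction we must allow direct summands of $V$. By a \emph{projector} we mean a collection $\pi$ of idempotents, acting on the sheaves $V_\ell$ and on the variations attached to all embeddings of $K$, and compatible with the comparison isomorphisms. We will prove \eqref{main 1} with $V$ replaced by any $\pi V$, and with the extensions pushed out by $\pi$. Note that $\pi$ has constant operator norm. So applying $\pi$ increases $R$ by at most a constant factor. It also preserves unramified classes and condition \eqref{W}.

If $p:B\dashrightarrow B'$ is defined over $K$, there is a projector $\pi_p$ with image $V^p$. Indeed $V^p$ is the space of invariants of the connected monodromy group of the generic fibre. This group is reductive and is normalized by $\pi_1(B)$, so $V^p$ has a canonical complement in each realization. The decomposition is one of Hodge structures, by the theorem of the fixed part on the fibres.

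\begin{lem}\label{lem const}
Let $\xi\in\Gamma_\R$ with $[\xi]=0$. Then neither $R(\xi_b)$ nor the property $\xi\in\Gamma_b\otimes\R$ depends on $b$. If $V$ has no nonzero geometric invariants, then $\nu_\xi=0$ and $\xi\in\Gamma_b\otimes\R$ for all $b$.
\end{lem}

\begin{proof}
The kernel of $\xi\mapsto[\xi]$ is defined over $\Q$, and by comparison it is the same for all embeddings of $K$. The assertions on regulators follow from Lemma \ref{lem flat}(1). By inflation-restriction, the $\ell$-adic class of a rational element of this kernel comes from $H^1(K,V_\ell^{0})$, where $V^0_\ell$ is the direct summand of geometric invariants. The local vanishing of such a class is not affected by finite extensions.
\end{proof}

To prove Theorem \ref{main thm} we may enlarge $K$, and replace $B$ by any smooth variety which is dominant and generically finite over it, since pull-back is injective on $H^1$. We make the following reductions.
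\begin{enumerate}
\item[(a)] The algebraic monodromy group of $V$ is connected, and $V=V^{\mathrm{var}}$. By Lemma \ref{lem const} we may then replace $\Gamma$ by a complement of the kernel of $\xi\mapsto[\xi]$.
\item[(b)] For $\ell=2,3$, the group $\pi_1(B)$ acts trivially modulo $\ell^2$ on a lattice in $V_\ell$. Its image in $\mathrm{GL}(E_\ell)$ is then a pro-$\ell$ group, and the local monodromies are unipotent.
\item[(c)] $B$ is the generic fibre of $\bar{\mathcal B}\setminus\mathcal D$, where $\bar{\mathcal B}$ is regular, flat and projective over $\mathcal O_K$, and $\mathcal D$ is a strict normal crossing divisor containing the fibres above $2$ and $3$. The sheaves $E_2$ and $E_3$ extend to lisse sheaves on $\bar{\mathcal B}\setminus\mathcal D$.
\end{enumerate}
For (c), we spread out $X$ and $\Gamma$, and then take an alteration \cite[Thm 8.2]{dJ}.

Let $\mathcal D_\alpha$ be the horizontal components of $\mathcal D$, with generic fibres $D_\alpha$. The kernel of $\res_\alpha$ can be read off from the action of the inertia group of $D_\alpha$ on $E_\ell$. So the set $I(\xi)$ does not depend on the complex embedding, nor on the geometric component of $D_\alpha$. The model and the functions $\lambda_\alpha$ define heights $h_{D_\alpha}$ on $B(\Qb)$, all of whose local terms are nonnegative.

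\begin{lem}\label{lem finite}
Let $b\in B(L)$, $\xi\in\Gamma_b\otimes\R$ and $\alpha\in I(\xi)$. Then the closure of $b$ in $\bar{\mathcal B}$ does not meet $\mathcal D_\alpha$.
\end{lem}

\begin{proof}
By linearity we may assume that $\xi\in\Gamma_b$. Suppose that $b$ reduces at a place $w$ to a point $x\in\mathcal D_\alpha$, and choose $\ell\in\{2,3\}$ with $w\nmid\ell$. Consider the complement of $\mathcal D$ in the strict henselization of $\bar{\mathcal B}$ at $x$. By (b) and Abhyankar's lemma, its fundamental group acts on $E_\ell$ through a product of copies of $\Z_\ell(1)$, one for each component of $\mathcal D$ through $x$. The factor indexed by $\alpha$ acts as an inertia group of $D_\alpha$. Its logarithm $N_\alpha:E_\ell\to V_\ell(-1)$ commutes with the fundamental group of the complement of $\mathcal D$ in the henselization at $x$, hence with the Galois group of $L_w$. Since $\xi_b$ is unramified, $\xi$ has a lift $e\in E_\ell$ fixed by this Galois group. Then $N_\alpha e=0$ by \eqref{W}, so that $\res_\alpha(\xi)=0$.
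\end{proof}

This is the only place where \eqref{W} is used.

\begin{pro}\label{pro height}
Assume that $\varphi_{\xi_0}$ is strictly plurisubharmonic at some point of $B(\C)$. There exist a dense open subset $U_0\subset B$ and a constant $C$ such that
\begin{equation*}
1+h(b)\leq C\bigl(1+R(\xi_b)\bigr)
\end{equation*}
for all $b\in U_0(\Qb)$ and all $\xi\in\Gamma_b\otimes\R$ in a fixed neighbourhood of $\xi_0$.
\end{pro}

\begin{proof}
We may take for $h$ an ample height on $\bar B$. By Proposition \ref{pro big}, a multiple of $D_{\xi_0}$ is linearly equivalent to the sum of an ample divisor and an effective divisor. So $1+h\leq C_1(1+h_{D_{\xi_0}})$ on a dense open set $U_0$. We also have $h_D\leq C_2(1+h)$. If $\xi$ is close to $\xi_0$, then $I(\xi)\supset I(\xi_0)$. By Lemma \ref{lem finite}, only the archimedean places then contribute to $h_{D_{\xi_0}}(b)$. Proposition \ref{pro lower}, applied at each embedding of $K$, gives
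\begin{equation*}
h_{D_{\xi_0}}(b)\leq\varepsilon\,h_D(b)+C\bigl(1+R(\xi_b)\bigr).
\end{equation*}
It remains to take $\varepsilon=1/(2C_1C_2)$.
\end{proof}

A sequence $(b_j)$ in $B(\Qb)$ is \emph{generic} if every proper closed subset contains only finitely many of its terms. Let $\mu_j$ be the uniform probability measure on the conjugates of $b_j$ over $K$ in $B(\C)$. The next lemma is proved by the classical method of auxiliary polynomials.

\begin{lem}\label{lem mass}
Let $(b_j)$ be a generic sequence of bounded height. A subsequence of $(\mu_j)$ tends to a probability measure $\mu$ on $B(\C)$, and $\mu$ gives no mass to proper analytic subsets of coordinate polydiscs.
\end{lem}

\begin{proof}
The integrals $\int\lambda\,\dd\mu_j\leq[K:\Q]\,h_D(b_j)$ are bounded, which gives the first assertion. Put $\delta=\dim B$. An analytic set is a countable union of submanifolds. So if the second assertion fails, there are holomorphic coordinates $z_1,\ldots,z_\delta$, defined near a closed unit polydisc inside an affine open subset $B_0$ over $K$, such that
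\begin{equation*}
S=\{z_1=0,\ |z_2|,\ldots,|z_\delta|\leq1/2\}
\end{equation*}
has positive mass. Choose algebraically independent functions $x_1,\ldots,x_\delta\in\mathcal O(B_0)$. Let $A$ be large, and let $r$ be an integer which is large in terms of $A$. The constants $C$ below depend on neither $A$ nor $r$.

There are at least $\exp(r^{\delta+1})$ polynomials in $x_1,\ldots,x_\delta$ of degree less than $r$ in each variable, with integer coefficients in $[0,e^r]$. They are bounded by $e^{Cr}$ on the polydisc. On $\{z_1=0\}$ each of them has $O_A(r^{\delta-1})$ Taylor coefficients of order less than $Ar$. By the box principle, with $\exp(O_A(r^\delta))$ boxes, there is a nonzero difference $g$ of two such polynomials for which all these coefficients are at most $e^{-Ar}$. By Cauchy's estimate for the other coefficients, $|g|<e^{(C-A/2)r}$ on $S$, hence on a neighbourhood of $S$. For large $j$ we have $g(b_j)\neq0$, and this neighbourhood has mass at least $\mu(S)/2$ for $\mu_j$. The product formula gives
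\begin{equation*}
0\leq Cr\bigl(1+h(b_j)\bigr)+\Bigl(C-\frac A2\Bigr)r\,\frac{\mu(S)}{2[K:\Q]},
\end{equation*}
which is false for large $A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main thm}]
We argue by induction on $\dim B$, the case of a point being trivial, and we make the reductions (a)--(c). Suppose that the conclusion fails. There are countably many closed subsets of $B$ over $\Qb$, and $R$ is homogeneous in $\xi$. So we can find a generic sequence $(b_j)$ and elements $\xi_j\in\Gamma_{b_j}\otimes\R$ with $\|[\xi_j]\|=1$, such that $R_j=R((\xi_j)_{b_j})$ satisfies
\begin{equation*}
R_j\to0\quad\textrm{in case \eqref{main 1}},\qquad R_j=o(1+h(b_j))\quad\textrm{in case \eqref{main 2}}.
\end{equation*}
We may assume that $\xi_j$ tends to some $\xi$, and then $[\xi]\neq0$.

Suppose first that $\varphi_\xi$ is strictly plurisubharmonic somewhere. In both cases, Proposition \ref{pro height} shows that $h(b_j)$ is bounded, and therefore $R_j\to0$. Let $\mu$ be as in Lemma \ref{lem mass}. Since $\nu_{\xi_j}\to\nu_\xi$ locally uniformly, $\mu$ is supported on the zero set of $\nu_\xi$. By Lemmas \ref{lem flat}(3) and \ref{lem mass} this set has mass zero, a contradiction.

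Suppose now that $\varphi_\xi$ is nowhere strictly plurisubharmonic, and let $p:B\dashrightarrow B'$ be given by Proposition \ref{pro deg}. Then $V^p\neq0$, and its period map is constant on the fibres of $p$. This is impossible if $f$ has maximal variation, so we are in case \eqref{main 1}.

We spread out $p$ over a variety over $\Qb$ and specialize it at a general algebraic point. By generic topological triviality, this does not change the image in $\pi_1(B(\C))$ of the fundamental group of the general fibre. So, after enlarging $K$ and shrinking $B$ and $B'$, we may assume that $p$ is a smooth morphism over $K$, and a topological fibration with connected fibres at every embedding. We replace $V$ by $\pi_pV$. We still have $[\xi]\neq0$ and $R_j\to0$, and now $V$ has finite monodromy on every fibre of $p$.

Enlarging $K$ again, choose a smooth geometrically connected subvariety $B''\subset B$ which is \'etale over $B'$. For large $j$, the fibre through $b_j$ meets $B''$ at a point $b_j''$, and these points form a generic sequence in $B''$. By Lemmas \ref{lem flat}(2) and \ref{lem const} applied to this fibre, we have $\xi_j\in\Gamma_{b''_j}\otimes\R$ and $R((\xi_j)_{b_j''})=R_j$. The induction hypothesis gives $[\xi_j]|_{B''}\to0$, so that $[\xi]|_{B''}=0$. But $[\xi]$ vanishes on the fibres of $p$, so it is inflated from a class on $\pi_1(B'(\C))$ with values in a direct summand of $V_\R$. The image of $\pi_1(B''(\C))$ has finite index in this group. Hence $[\xi]=0$, a contradiction.
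\end{proof}

Corollary \ref{cor inj} follows at once, since an element with $\xi_b=0$ lies in $\Gamma_b$ and satisfies $R(\xi_b)=0$.

\section{Applications}\label{sec appl}

\subsection{The locus of linear relations}

For $b\in B(\Qb)$, let $\Gamma_b^0$ be the space of those $\xi\in\Gamma_b$ such that $R(\xi_b)=0$. It contains the kernel of the specialization at $b$, and conjecturally it is equal to this kernel. The following is a statement of Zilber--Pink type, which includes the isolated points.

\begin{thm}
Assume \eqref{W}. The map $b\mapsto\Gamma_b^0$ takes finitely many values, and the set of $b$ such that $\Gamma_b^0\neq0$ is Zariski closed in $B(\Qb)$.
\end{thm}

\begin{proof}
Let $b\in U(\Qb)$ and $\xi\in\Gamma^0_b$. Then $[\xi]=0$ by \eqref{main 1}, so that $\xi\in\Gamma^0_{b'}$ for all $b'\in B(\Qb)$ by Lemma \ref{lem const}. Thus $\Gamma_b^0$ is constant on $U$, and the set in question is either $B(\Qb)$ or disjoint from $U$. We conclude by induction on the dimension, using resolutions of the components of $B\setminus U$.
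\end{proof}

\subsection{Exotic relations for the elliptic dilogarithm}

Let $N\geq4$, and let $(A,P)$ be an elliptic curve with a point of order $N$. For $1\leq a<N/2$, let $\xi_a\in K_2(A)\otimes\Q$ be Bloch's element attached to $aP$, normalized as an Eisenstein symbol. If $A(\C)=\C/\Lambda$ has area $v$, put
\begin{equation*}
\mathcal K_A(z)=v^{3/2}\sum_{\omega\in\Lambda\setminus\{0\}}\frac{\exp\bigl(\pi(z\bar\omega-\bar z\omega)/v\bigr)}{\omega^2\bar\omega}.
\end{equation*}
By \cite{Blo}, the norm of the regulator of $\sum n_a\xi_a$ is a constant multiple of $|\sum n_a\mathcal K_A(aP)|$. On the real points of a real curve, $\mathcal K_A$ is proportional to the elliptic dilogarithm. Bloch and Grayson \cite{BG} found numerically some curves over $\Q$ for which an integral combination $\sum n_a\xi_a$, with the $n_a$ not all zero, has regulator zero. Over a number field, we call such a combination an \emph{exotic relation} if its regulator vanishes at every embedding.

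\begin{thm}\label{thm exotic}
For each $N\geq4$ there is $c_N>0$ such that the following holds for all but finitely many $(A,P)\in Y_1(N)(\Qb)$. The elements $\xi_a$ are linearly independent in $K_2(A)\otimes\Q$. If $(A,P)$ is defined over $L$ and $\sum n_a\xi_a$ is a real linear combination of integral elements in their span, then
\begin{equation*}
\frac1{[L:\Q]}\sum_{\tau:L\to\C}\Bigl|\sum_an_a\mathcal K_{A^\tau}(aP^\tau)\Bigr|^{2/3}\geq c_N\max_a|n_a|^{2/3}\,\bigl(1+h(j(A))\bigr).
\end{equation*}
In particular, only finitely many pairs $(A,P)$ over $\Qb$ carry an exotic relation.
\end{thm}

\begin{proof}
The $\xi_a$ are defined on the universal curve over $Y_1(N)$. This family has maximal variation, and it satisfies \eqref{W} by Remark \ref{rem W}. By Theorem \ref{main thm}, it suffices to show that every nontrivial combination $\sum n_a\xi_a$ has a nonzero residue.

Take a cusp at which $P$ is a point $\zeta q^{t/N}$ of the Tate curve with parameter $q$, where $\zeta$ is a root of unity. Every $t\in\Z/N\Z$ occurs in this way. The residue there is a nonzero multiple of $\sum_an_aB_3(\{at/N\})$, where $B_3$ is the third Bernoulli polynomial \cite{SS}. Put $S(t)=\sum_an_a\sin(2\pi at/N)$. By the Fourier expansion of $B_3$, the vanishing of all residues means that
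\begin{equation*}
\sum_{r\geq1}\frac{S(rt)}{r^3}=0\qquad(t\in\Z/N\Z).
\end{equation*}
Choosing $t$ with $|S(t)|$ maximal, we get $|S(t)|\leq(\zeta(3)-1)|S(t)|$. So $S=0$, and all the $n_a$ vanish.
\end{proof}

For $N=7,8,10$, Brunault, de Jeu, Liu and Rodriguez Villegas \cite{BJLR} proved the independence of these elements over certain families of cubic and quartic fields, when the parameter is large. Theorem \ref{thm exotic} extends this to every $N\geq 4$ and to all number fields at once. It also shows that, apart from finitely many pairs $(A,P)$, the span of the $\xi_a$ contains at most $[L:\Q]$ independent integral elements, and that their regulator determinant is nonzero when this number is reached, as Beilinson's conjecture predicts.

\end{document}
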